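\documentclass[preprint,aps,12pt,nofootinbib,tightenlines]{revtex4}
\usepackage{amssymb}
\usepackage{amsmath}

\begin{document}
\title{Counterterms out of Gravity at Every Loop Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gravitons generate a Lee-Wick term for the photon at one loop, but this term drops out of the $S$ matrix. We derive a closed recursion for the leading four-particle counterterms that do not drop out, and solve it explicitly through five loops. We then prove that the $L$-loop four-photon counterterm has a non-zero $1/\epsilon^L$ pole for every $L$. The Maxwell-Einstein theory, with or without the Lee-Wick term, thus requires a new physical counterterm at each order of the loop expansion.
\end{abstract}
\maketitle

Newton's constant $G$ has negative mass dimension, so power counting allows new divergences at each loop order of quantum gravity. It does not say that they occur. A divergence that vanishes on the equations of motion can be absorbed into the fields, and pure gravity is finite at one loop for this reason \cite{tHV}. Physical divergences have been established one order at a time: at one loop for gravity coupled to scalars or photons \cite{tHV,DvN}, at two loops for gravitons with or without matter \cite{GS,BCDE}, and at four loops in $N=4$ supergravity \cite{N4}.

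In an effective field theory, divergences carry information \cite{Donoghue}. The highest pole at each order fixes the highest power of the logarithm in an amplitude, which is independent of the short-distance physics. These poles follow from one-loop data \cite{BC}. Recursions for them are known in massless scalar theories \cite{KPV} and in supersymmetric Yang-Mills theories \cite{Bork}. A recursion has recently given the gravitational leading logarithms of a scalar mass through three loops \cite{MSVV}. A recursion alone, however, does not exclude cancellations at higher orders.

In \cite{WZ}, F.~Wu and M.~Zhong found that the one-loop photon self-energy of the Maxwell-Einstein theory requires the counterterm $(\nabla_\mu F^{\mu\nu})^2$, and interpreted it as a massive Lee-Wick photon \cite{LW}. The same operator appears in the non-abelian theory \cite{EPR}. A.~Rodigast and T.~Schuster \cite{RS} objected that its coefficient depends on the gauge and that it is only one term of an infinite series. Such corrections to the propagator can be removed by field redefinitions \cite{Anselmi}. What remains at one loop is the $F^4$ divergence of \cite{DvN}, which has been recovered and extended with on-shell methods \cite{AHLR,RGGR,FRS}.

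In this work we go from one loop to all loops. The paper has two parts. In the first, we derive the recursion for the leading poles and give its solution through five loops. In the second, we prove that the four-photon pole is non-zero at every order. To our knowledge, this has not been shown before for any amplitude of four-dimensional Einstein gravity, with or without matter. Our inputs are the known tree amplitudes, the highest-pole equation of \cite{BC}, the one-loop formula of \cite{PW,RGGR}, and the one-loop coefficient of \cite{DvN}.

We take the action proposed in \cite{WZ}, with no cosmological constant:
\begin{equation}
S=\int d^4x\sqrt{-g}\,\Big[-\frac{{\cal R}}{16\pi G}-\frac14F_{\mu\nu}F^{\mu\nu}+\frac{a_1}{M_P^2}(\nabla_\mu F^{\mu\nu})^2\Big].
\label{action}
\end{equation}
Higher derivative terms are treated as perturbations. With $({\cal D}A)^\nu=\nabla_\mu F^{\mu\nu}$, the gauge part is $\frac12A\,{\cal D}(1+2a_1{\cal D}/M_P^2)A$. The substitution $A\to(1+2a_1{\cal D}/M_P^2)^{-1/2}A$ turns it into the Maxwell action. This substitution is local order by order and has unit Jacobian in dimensional regularization. Hence $a_1$ appears in no amplitude, and we set it to zero. We use units with $8\pi G=1$.

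Let $c_i$ be the couplings of a basis of higher derivative operators that are independent on shell, and let $\beta_i(c)$ be their one-loop beta functions. In $4-\epsilon$ dimensions, the $\mu$ independence of the bare couplings implies that the leading $L$-loop counterterm of $c_i$ is \cite{BC}
\begin{equation}
\frac{1}{L!\,\epsilon^L}\Big(\sum_j\beta_j\frac{\partial}{\partial c_j}\Big)^Lc_i .
\label{pole}
\end{equation}
We evaluate this at $c=0$, so we need the Taylor coefficients of the one-loop flow that starts from the Maxwell-Einstein action. Evanescent operators such as the Gauss-Bonnet term have tree amplitudes of order $\epsilon$ and affect only lower poles.

Take all particles incoming, with $s=(p_1+p_2)^2$, $t=(p_1+p_3)^2$ and $u=(p_1+p_4)^2$. Up to phase conventions, the non-zero four-point tree amplitudes are
\begin{align}
{\cal A}(\gamma^-\gamma^-\gamma^+\gamma^+)&=\langle12\rangle^2[34]^2\Big(\frac{s}{tu}+P\Big),\nonumber\\
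{\cal A}(h^-\gamma^-h^+\gamma^+)&=\langle12\rangle^2[34]^2\langle1|2|3]^2\Big(\frac{1}{stu}+W\Big),\label{trees}\\
{\cal A}(h^-h^-h^+h^+)&=\langle12\rangle^4[34]^4\Big(\frac{1}{stu}+R\Big).\nonumber
\end{align}
The first terms are those of the Maxwell-Einstein theory (see, e.g., \cite{FRS}). The contact terms $P$, $W$ and $R$ are polynomials in $s,t,u$, with $P$ and $R$ symmetric in $t$ and $u$. They are linear in the $c_i$ and vanish at the start of the flow.

With $\ell=-\ln(\mu/\mu_0)/8\pi^2$, the one-loop flow is \cite{PW,RGGR}
\begin{equation}
\frac{d{\cal A}}{d\ell}=\sum_{s,t,u}\ \sum_{\rm pairs}\int\frac{d\Omega}{4\pi}\,{\cal A}_{\rm left}\,{\cal A}_{\rm right}.
\label{flow}
\end{equation}
The sums run over the channels and over the two-particle intermediate states, with a factor $\frac12$ for identical particles. Infrared terms are removed as follows. Put $x=\sin^2(\theta/2)$ and $y=1-x$. When a contact term multiplies a graviton exchange, $\int_0^1dx\,f(x)/x$ stands for $\int_0^1dx\,[f(x)-f(0)]/x$. This removes the soft divergence; gravity has no collinear divergence \cite{Weinberg}. The product of two Maxwell-Einstein amplitudes can contribute only to $P$, by dimensional analysis. Its ultraviolet part gives \cite{DvN,AHLR,RGGR,FRS}
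\begin{equation}
\frac{dP}{d\ell}\Big|_{\ell=0}=b\equiv\frac{137}{15}.
\end{equation}

The flow closes on (\ref{trees}). Each amplitude there has equally many photons of the two helicities, and likewise for gravitons. Sewing two amplitudes preserves this property, so no other four-point amplitude runs. In particular, the three-point couplings Weyl$^3$ and Weyl$\,F^2$ are not generated, because they would contribute to $h^+h^+h^+h^-$ and $h^+h^+\gamma^+\gamma^+$. Operators with five or more legs do not enter (\ref{flow}).

Write $X=(P,W,R)=\sum_{L\ge1}X_L\ell^L/L!$. Then $P_L$ is homogeneous of degree $L-1$, while $W_L$ and $R_L$ have degree $L-3$. By (\ref{pole}), the leading $L$-loop four-photon counterterm is, with $G$ restored,
\begin{equation}
\frac{8\pi G}{L!}\Big(-\frac{G}{\pi\epsilon}\Big)^L\langle12\rangle^2[34]^2\,P_L(s,t,u).
\label{ct}
\end{equation}
It corresponds to an operator $\nabla^{2L-2}F^4$. Equation (\ref{flow}) becomes
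\begin{equation}
X_{L+1}={\cal K}X_L+\sum_{k=1}^{L-1}\binom Lk X_k*X_{L-k},\qquad X_1=(b,0,0).
\label{rec}
\end{equation}
Here $*$ is the product of two contact terms in (\ref{flow}), and ${\cal K}$ is the product of a contact term with a Maxwell-Einstein amplitude, taken in both orders.

To compute ${\cal K}$, restrict a homogeneous polynomial $F(s,t,u)$ to each channel:
\[
F^s=F(1,-x,-y),\qquad F^t=F(-y,1,-x),\qquad F^u=F(-y,-x,1).
\]
Conversely, a polynomial $g(y)$ is made homogeneous, of the degree $d$ required by the context, by
\[
[g]_s=s^dg(-u/s),\qquad [g]_t=t^dg(-s/t),\qquad [g]_u=u^dg(-s/u).
\]
We abbreviate $[g]_{t+u}=[g]_t+[g]_u$.

Describe the rotation between the initial and final pairs by $(\xi,\eta)\in SU(2)$, with $|\xi|^2=y$ and $|\eta|^2=x$. The amplitude between helicity differences $\lambda\ge\lambda'$ has the form $\xi^{\lambda+\lambda'}\eta^{\lambda-\lambda'}g(y)$. For $\lambda<\lambda'$ the second factor is $\bar\eta^{\lambda'-\lambda}$. From (\ref{trees}) one finds
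\[
\begin{array}{c|ccccccc}
&\gamma^+\gamma^+&h^+h^+&h^+\gamma^+&h^+\gamma^-&\gamma^+\gamma^-&\gamma^+\gamma^-\leftrightarrow h^+h^-&h^+h^-\\ \hline
\lambda,\lambda'&0,0&0,0&1,1&3,3&2,2&4,2&4,4\\
\text{tree }g&1/xy&1/xy&1/xy&1/xy&y/x&1/xy&1/xy\\
\text{contact }g&P^s&R^s&W^s&W^u&P^t&W^t&R^t
\end{array}
\]
All columns except the sixth are elastic.

In (\ref{flow}), the first amplitude is evaluated at $(\xi',\eta')$ and the second at $(\bar\xi'\xi+\eta'\bar\eta,\ \bar\xi'\eta-\eta'\bar\xi)$. We expand the second binomially. The phase integrals keep only the monomials $x'^ay'^{a'}$, whose average is $a!\,a'!/(a+a'+1)!$. For example, with $B_j=\binom njx^jy^{n-j}$, an elastic amplitude $g$ acts on an elastic contact term as
\begin{equation}
y^n\ \mapsto\ \sum_{j=0}^n\binom{n+2\lambda}{j}B_j\int_0^1dx'\,g(y')\,x'^jy'^{\,n+2\lambda-j}.
\label{conv}
\end{equation}
When the contact term is $W^t$, its factor $\eta^2$ or $\bar\eta^2$ gives three such sums. They are simplified with $N=n+7$, $I_j=(j-1)!(N-j)!/N!$ and
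\[
\tbinom{N-1}{j}I_j=\tfrac1j-\tfrac1N,\qquad \tbinom{N-1}{j-1}I_j=\tfrac1N,\qquad \tbinom{N-1}{j-2}I_j=\tfrac1{N+1-j}-\tfrac1N .
\]
The result is
\begin{align}
({\cal K}X)_P&=2[k_0P^s]_s+2[k_2P^t+m_{PW}W^t]_{t+u},\nonumber\\
({\cal K}X)_R&=2[k_0R^s]_s+2[k_4R^t+m_{RW}W^t]_{t+u},\label{K}\\
({\cal K}X)_W&=2[k_1W^s]_s+2[k_3W^u]_u+[k_WW^t+m_{WP}P^t+m_{WR}R^t]_t .\nonumber
\end{align}
With $H_n=\sum_{j=1}^n1/j$, the operators are
\begin{align}
k_0y^n&=-H_ny^n+\sum_{j\ge1}\frac{B_j}{j},\qquad\quad k_2y^n=-H_{n+4}y^n-\frac1{n+5}+\sum_{j\ge1}\frac{B_j}{j},\nonumber\\
k_\lambda y^n&=-H_{n+2\lambda-1}y^n+\sum_{j\ge1}\Big(\frac1j+\frac1{n+2\lambda-j}\Big)B_j\qquad(\lambda=1,3,4),\nonumber\\
k_Wy^n&=-\Big(H_{n+6}+H_{n+7}+\frac32\Big)y^n\nonumber\\
&\quad+\sum_{j\ge1}\Big[\frac2j-\frac2{j+1}+\frac1{j+2}+\frac1{x^2}\Big(\frac{y^2}{n+8-j}-\frac1{n+7}\Big)\Big]B_j,\nonumber\\
m_{WP}y^n&=\frac1{x^2}\sum_{j\ge2}\Big(\frac1{n+6-j}-\frac1{n+5}\Big)B_j,\label{ops}\\
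m_{WR}y^n&=\sum_{j\ge0}\Big(\frac1{j+2}+\frac1{n+6-j}\Big)B_j,\nonumber\\
m_{PW}y^n&=-\frac1{n+7}+\sum_{j\ge0}\Big(\frac{x^2}{j+2}+\frac{y^2}{n+6-j}\Big)B_j,\nonumber\\
m_{RW}y^n&=\frac{y^n}{(n+6)(n+7)}+\sum_{j\ge1}\Big(\frac1{n+6-j}-\frac2{n+7-j}+\frac1{n+8-j}\Big)B_j.\nonumber
\end{align}
All right-hand sides are polynomials. The operator $k_0$ includes the factor $\frac12$ for identical particles, and $k_W$ is the sum of the rescatterings of the photon pair and of the graviton pair.

The first orders are now easy to obtain. Put $v=tu$. Within the $P$ component, ${\cal K}$ acts as
\begin{gather*}
1\mapsto\tfrac{137}{30}s,\qquad s\mapsto\tfrac{49}{10}s^2+\tfrac{10}3v,\qquad s^2\mapsto\tfrac{363}{70}s^3+\tfrac{43}7sv,\qquad v\mapsto\tfrac43s^3-\tfrac{13}{30}sv,\\
s^3\mapsto\tfrac{761}{140}s^4+\tfrac{26}3s^2v-\tfrac56v^2,\qquad sv\mapsto\tfrac97s^4+\tfrac{19}{210}s^2v+\tfrac{40}{21}v^2 .
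\end{gather*}
The same six monomials contribute $0$, $0$, $t/42$, $0$, $st/84-t^2/24$ and $-t^2/42$ to $W$. We also need
\[
{\cal K}(0,t,0)=\Big(\tfrac1{21}(s^4+10s^2v+30v^2),\ -\tfrac43s^2+\tfrac{17}{30}st+\tfrac5{14}t^2,\ \tfrac1{21}(t^2+u^2)\Big).
\]
The products of four-photon contact terms follow from (\ref{conv}):
\begin{gather*}
1*1=\tfrac7{10}s^2-\tfrac25v,\qquad 1*s=\tfrac23s^3-\tfrac12sv,\qquad s*s=\tfrac1{42}(27s^4-23s^2v+10v^2),\\
1*s^2=\tfrac12s^4+\tfrac17(t^4+u^4),\qquad 1*v=\tfrac1{12}s^4-\tfrac1{30}(t^4+u^4).
\end{gather*}
Inserting these in (\ref{rec}), the non-zero coefficients through five loops are
\begin{align}
P_1&=b,\qquad P_2=\frac{b^2}{2}s,\qquad P_3=\frac{b^2}{60}(231s^2+52v),\nonumber\\
P_4&=\frac{b^2}{1800}(70897s^3+17234sv),\qquad W_4=\frac{11b^2}{120}t,\nonumber\\
P_5&=\frac{b^2}{1800}\Big(\frac{24739185}{28}s^4+\frac{7650763}{35}s^2v+\frac{11527623}{70}v^2\Big),\label{five}\\
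W_5&=\frac{b^2}{1800}\Big(-220s^2+\frac{78751}{84}st-\frac{185105}{56}t^2\Big),\qquad R_5=\frac{11b^2}{2520}(t^2+u^2).\nonumber
\end{align}

We now turn to the second part and prove that $P_L\ne0$ for every $L$. The terms of (\ref{rec}) have both signs, so we do not compare their sizes. We follow instead the powers of two in their denominators, as in the classical proof that $H_n$ is not an integer for $n>1$. A rational number is called integral if its denominator is odd, and congruences refer to such numbers. For polynomials, both notions apply to each coefficient.

Define
\[
q_L=2\ \ (0\le L\le3),\qquad q_L=4\ \ (4\le L\le6),\qquad q_L=8\ \ (7\le L\le14).
\]
For $L\ge15$, let $q_L$ be the largest power of two not exceeding $L+2$. Set
\[
N_L=\frac{225}{b^2}\,q_0q_1\cdots q_{L-1},\qquad (2p_L,\,w_L,\,2r_L)=N_LX_L .
\]
The factor $225/b^2$ is a ratio of odd integers. By (\ref{five}), $p_L$, $w_L$ and $r_L$ are integral for $L\le5$. The induction below shows that they remain so.

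We first show that the quadratic terms of (\ref{rec}) contribute only multiples of $8$ to $N_{L+1}X_{L+1}$ for $L\ge5$, provided the lower orders are integral. Their angular integrands have degree at most $L+2$ in $x'$. Integration therefore costs at most a factor $1/\Lambda$, where $\Lambda$ is the largest power of two not exceeding $L+3$. We have $q_Lq_{L-1}=2\Lambda$ for $L=5,6$, and $q_Lq_{L-1}\ge4\Lambda$ for $L\ge7$. Since the $q_j$ do not decrease, $N_{L+1}/(N_kN_{L-k})$ is a multiple of $q_Lq_{L-1}/2$. If $k\ge3$, $L-k\ge3$ and $L\ge7$, it is a multiple of $2q_Lq_{L-1}$.

A product of two $P$'s has a further factor $4$ from $N_kP_k=2p_k$. It also has a factor $2$, either from $k\leftrightarrow L-k$ or from the central binomial coefficient. It is thus a multiple of $4q_Lq_{L-1}/\Lambda$, hence of $8$. The factor $\frac12$ in the $s$ channel does no harm: for $L=5,6$ that integrand has degree at most $4$ and costs only $2/\Lambda$, and for $L\ge7$ a factor $2$ is to spare. Every other product has $k\ge3$, $L-k\ge3$ and $L\ge7$. Indeed, $W_k=R_k=0$ for $k\le3$, and $P_1$ and $P_2$ have no partial wave with the spin $J\ge4$ of an $h^+h^-$ pair. Such a product is a multiple of $2q_Lq_{L-1}/\Lambda$, hence of $8$. (In the product of two $R$'s, the factor $4$ absorbs the $\frac12$.)

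For $L\ge5$ and $q=q_L$, the recursion therefore reads
\begin{align}
p_{L+1}&\equiv[2qk_0p_L^s]_s+[2qk_2p_L^t+qm_{PW}w_L^t]_{t+u}\pmod 4,\nonumber\\
r_{L+1}&\equiv[2qk_0r_L^s]_s+[2qk_4r_L^t+qm_{RW}w_L^t]_{t+u}\pmod 4,\label{lin}\\
w_{L+1}&\equiv[2qk_1w_L^s]_s+[2qk_3w_L^u]_u+[qk_Ww_L^t+2qm_{WP}p_L^t+2qm_{WR}r_L^t]_t\pmod 8.\nonumber
\end{align}
By (\ref{ops}), every term is a sum of fractions $1/j$ with $j\le L+4$. In $k_0$, $k_1$ and $k_3$ one has $j\le L+2$.

From here on, a congruence with no modulus is taken modulo $2$. Let $Q\ge8$ be a power of two. For $j<2Q$, the number $Q/j$ is odd only if $j=Q$, and $QH_j$ is odd only if $j\ge Q$. Applied to (\ref{ops}), this gives, for $i=0,1$,
\begin{equation}
Qk_Wy^{Q-6+i}\equiv x^iy^{Q-6},\quad Qm_{PW}y^{Q-6+i}\equiv x^iy^{Q-4},\quad Qm_{RW}y^{Q-6+i}\equiv x^iy^{Q-8}.
\label{A}
\end{equation}
In the same way,
\begin{gather}
Qk_Wy^{Q-7}\equiv Qm_{WP}y^{Q-5}\equiv\frac{1+y^{Q-6}}{x^2},\qquad Qm_{PW}y^{Q-7}\equiv Qk_2y^{Q-5}\equiv1,\nonumber\\
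Qm_{RW}y^{Q-7}\equiv Qk_4y^{Q-7}\equiv y^{Q-8},\label{B}\\
Qm_{WR}y^{Q-6}\equiv y^{Q-6},\qquad Qm_{WP}y^{Q-4}\equiv0,\qquad Qk_2y^{Q-4}\equiv y^{Q-4}.\label{C}
\end{gather}
The first expression in (\ref{B}) is, modulo $2$, a polynomial of degree $Q-8$. On any monomial of lower degree than those listed for it, $Q$ times each of these operators is even.

For $F$ of degree $d$, let $\tau(F)=\pm F(1,0,-1)$ be the coefficient of $y^d$ in $F^t$. The terms $[\ ]_t$ do not contribute to it. Setting $x=0$ in the other terms of (\ref{lin}) gives, with signs that will not matter,
\begin{align}
\pm\tau(w_{L+1})&\equiv2q\int_0^1\frac{dx}{x}\,(y\,w_L^s\pm y^5w_L^u)\pmod8,\label{tw}\\
\pm\tau(r_{L+1})&\equiv2q\int_0^1\frac{dx}{x}\,(r_L^s\pm y^7r_L^t)\pm q\int_0^1dx\,xy^5w_L^t\pmod4.\label{tr}
\end{align}
If $f$ is integral and has degree at most $2Q-2$, then $Q\int_0^1f\,dy$ is congruent to the coefficient of $y^{Q-1}$ in $f$.

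The induction passes from one power of two to the next. Let $Q\ge16$, and suppose that at $L=Q$
\begin{equation}
w_L\equiv[y^{Q-6}c_L]_t,\qquad p_L\equiv[y^{Q-4}c_L]_{t+u},\qquad r_L\equiv[y^{Q-8}c_L]_{t+u},
\label{pattern}
\end{equation}
with $c_Q=1$ or $c_Q=x$. We show that $p_L\not\equiv0$ for $Q\le L<2Q$, and that (\ref{pattern}) holds at $L=2Q$ with $Q$ replaced by $2Q$ and $c=1$.

For $Q\le L\le2Q-5$ we have $q=Q$, and all denominators are smaller than $2Q$. Every term of (\ref{lin}) that carries $2q$ is then even. By (\ref{A}), the form (\ref{pattern}) persists up to $L=2Q-4$, with $c_{L+1}(y)=c_L(1-y)$. Thus $c_L(1)=1$ for odd $L$. Moreover, $\tau(p_L)\equiv\tau(r_L)\equiv c_L(1)$.

We also need $\tau(w)$ modulo $4$. A term $y^i$ of $c_L$ gives $s^{Q-6+i}t^{m-i}$ in $w_L$, where $m=L-Q+3$. In (\ref{tw}), $Q\int yx^{m-i-1}dx$ is odd only if $m-i$ equals $Q-1$ or $Q$, and $Q\int y^{Q-1+i}x^{m-i-1}dx$ is odd only if $i=0$. Taking $m=Q-2$ and $m=Q-1$, we obtain
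\begin{equation}
\tau(w_{2Q-4})\equiv2c_{2Q-4}(1),\qquad\tau(w_{2Q-3})\equiv0\pmod4.
\label{tops}
\end{equation}

At $L=2Q-4$ the denominator $2Q$ appears, but only on the highest monomials. Their coefficients satisfy $\frac12\tau(w_L)\equiv\tau(p_L)\equiv\tau(r_L)$. By (\ref{B}) with $Q\to2Q$, their contributions are integral and cancel in pairs. Hence (\ref{pattern}) also holds at $L=2Q-3$, where $\tau(p_L)\equiv\tau(r_L)\equiv1$.

At $L=2Q-3$ we still have $q=Q$. In $w_L^t$, the coefficient of $y^{2Q-6}$ is a multiple of $4$ by (\ref{tops}), and that of $y^{2Q-7}$ is even. The next order is therefore integral. Equations (\ref{A})--(\ref{C}) give
\begin{align}
w_{2Q-2}^t&\equiv y^{2Q-6}+(\text{terms of degree}\le2Q-8),\label{seed}\\
p_{2Q-2}&\equiv[y^{2Q-4}+y^{Q-4}c_{2Q-2}+\delta]_{t+u},\label{pmid}
\end{align}
where $c_{2Q-2}=c_Q$ and $\delta$ is $0$ or $1$. The first term of (\ref{seed}) comes from $\tau(r_{2Q-3})$, and nothing cancels it. From now on $q=2Q$, which removes the lower terms of (\ref{seed}). By (\ref{A}), the form (\ref{pattern}) holds at $L=2Q-1$ and $L=2Q$, with $Q\to2Q$ and $c=1$.

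In (\ref{pattern}), $c_L$ is $1$, $x$ or $y$. So $p_L$ is congruent to a monomial times $t^j+u^j$ with $j\ge1$, which is non-zero. The three terms of (\ref{pmid}) are divisible by exactly $s^{2Q-3}$, $s^{Q-3}$ and, if $\delta=1$, $s$. They cannot cancel. This completes the inductive step.

It remains to reach $L=16$. The pattern has not yet formed at these orders, so we keep more binary digits. From (\ref{five}),
\[
p_5\equiv7s^4+4s^2v+2v^2\pmod8,\quad r_5\equiv4s^2\pmod8,\quad w_5\equiv6st+9t^2\pmod{16}.
\]
We apply (\ref{lin}) twice with $q=4$, listing the non-zero contributions in the order in which they appear there:
\begin{align*}
w_6&\equiv[4y^2]_s+[2+2y^2]_u+[(7+6y)+6y^2+4y^2]_t\equiv2s^2t+5t^3\pmod8,\\
p_6&\equiv[(2+y^4)+1]_{t+u}\equiv sv(v-s^2)\pmod4,\\
r_6&\equiv[3+2y]_{t+u}\equiv3s^3+sv\pmod4,\\
w_7&\equiv[2y^2]_s+[2+2y+3y^2+2y^3]_u+[(2+y^2)+(2+2y^2)+(2+2y+3y^3)]_t\\
&\equiv[xy^3+2y^2]_t\pmod4,\\
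p_7&\equiv[2]_s+[(2y+3y^4)+3y^4]_{t+u}\equiv2s(t^5+u^5)\pmod4,\\
r_7&\equiv[(1+y+y^2)+1]_{t+u}\equiv s^2v\pmod 2.
\end{align*}
In particular, $p_6$ and $p_7$ are non-zero.

For $7\le L\le11$ we have $q=8$, and all denominators are below $16$. From (\ref{ops}),
\[
8k_W(xy^3)\equiv xy^3+2(y+y^4)\pmod4,\qquad 8m_{PW}(xy^3)\equiv xy^4,\qquad 8m_{RW}(xy^3)\equiv x+x^4 .
\]
Hence $w_L^t\equiv xy^3+2z_L\pmod 4$ for $7\le L\le12$. For $8\le L\le12$,
\begin{equation}
w_L\equiv[xy^3]_t,\qquad p_L\equiv[xy^4]_{t+u},\qquad r_L\equiv[x+x^4]_{t+u}.
\label{eight}
\end{equation}
In this range $p_L^t\equiv y^4(x+x^{L-6})$ and $r_L^t\equiv x+x^4+x^{L-7}+x^{L-4}$.

The $s$ channel contributes $8k_1(yx^{L-7})$ to $z_{L+1}$. This is even for $L\le12$ and congruent to $y^6$ for $L=13$. The $u$ channel contributes $U_L=8k_3(y^3x^{L-7})$. Therefore
\[
z_{L+1}\equiv y+y^4+8k_Wz_L+([U_L]_u)^t+8m_{WP}p_L^t+8m_{WR}r_L^t ,
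\]
where $([y^j]_u)^t\equiv y^jx^{L-2-j}$. On the monomials that occur, $8k_W1\equiv0$, $8k_Wy\equiv1$, and
\begin{align*}
8k_Wy^n&\equiv x^{n-2}y^2+B_6\quad(n\ge2),& 8k_3y^n&\equiv y^n+\tbinom n2x^{n-2}y^2+B_8\quad(n\ge3),\\
8m_{WR}y^n&\equiv\tbinom n2x^{n-2}y^2+B_6,& 8m_{WP}y^n&\equiv\tbinom n2x^{n-4}y^2\quad(n\ge4).
\end{align*}
The iteration gives, modulo $2$,
\[
\begin{array}{c|l|l|l|l}
L&z_L&U_L&8m_{WP}p_L^t&8m_{WR}r_L^t\\ \hline
7&y^2&y^2&0&y^3\\
8&y+y^5&y^2+y^4&x^2y^2&0\\
9&1+y+y^2+y^3+y^5&y^2+y^5&x^2y^3&y^2\\
10&1+y+y^2+y^5+y^6&y^4+y^5&0&xy^2+x^4\\
11&1+y+y^2+y^4+y^6+y^7&y^3+y^6&0&y^3+x^4+x^5y\\
12&1+y+y^5+y^6+y^8&1+y^3+y^4+y^6&&\\
13&&y+y^3+y^5+y^6&&
\end{array}
\]

Next we evaluate (\ref{tw}) and (\ref{tr}) at $L=11$ and then at $L=12$. Let $z_{L,j}$ be the coefficient of $y^j$ in $z_L$. Modulo $4$, the two integrals $8\int dx\,yw^s_L/x$ and $8\int dx\,y^5w^u_L/x$ are
\[
\begin{array}{lll}
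L=11:&2+2(z_{11,0}+z_{11,1}),\quad&2+2(z_{11,0}+z_{11,2}),\\
L=12:&2(z_{12,1}+z_{12,2}),&2(z_{12,1}+z_{12,2}).
\end{array}
\]
All four are congruent to $2$, so $\tau(w_{12})\equiv\tau(w_{13})\equiv0\pmod8$.

In (\ref{tr}), a monomial $y^n$ of $r^s$ gives $-16H_n$, and one of $r^t$ gives $-16H_{n+7}$. For $L=11,12$, the polynomial $r_L^s$ has degree below $8$ modulo $2$. Also $r_{11}^t\equiv y^2+y^3+\dots+y^7$ and $r_{12}^t\equiv y^5+y^8$, each with an even number of terms. The first integral thus vanishes modulo $4$, and the second is $2(z_{L,1}+z_{L,2})$. At $L=12$, the highest monomials involve the denominator $16$, but they drop out because $\tau(w_{12})\equiv0\pmod 8$ and $\tau(r_{12})\equiv0\pmod4$. The outcome is
\begin{equation}
\tau(r_{12})\equiv0,\qquad\tau(r_{13})\equiv2\pmod4 .
\label{key}
\end{equation}

The last steps use (\ref{A})--(\ref{C}) with $Q=16$. At $L=12$, the three values of $\tau$ are divisible by enough powers of two that (\ref{eight}) extends to $L=13$. The coefficient of $y^9$ in $w_{13}^t$ is $2$ modulo $4$, and comes from $U_{12}$ alone. The coefficients of $y^{11}$ in $p_{13}^t$ and of $y^9$ in $r_{13}^t$ are odd. The contributions (\ref{B}) therefore cancel in pairs, and (\ref{eight}) extends to $L=14$.

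Consider the coefficients of $y^{11}$ and $y^{10}$ in $w_{14}^t$, modulo $4$. The terms $2[y^6]_s+2[U_{13}]_u$ give $(2,2)$. The $t$ channel adds $(0,2)$, by (\ref{key}) and (\ref{C}). The total is $(2,0)$. The coefficient of $y^9$ is even. In $r_{14}^t$ the coefficients of $y^{11}$ and $y^{10}$ are $(0,1)$ modulo $2$, and $p_{14}^t\equiv y^5+y^{12}$. One more step with $q=8$ gives an integral result:
\begin{align*}
w_{15}^t&\equiv xy^{10}+y^{10}+(\text{degree}\le8)\equiv y^{11}+(\text{degree}\le8),\\
p_{15}&\equiv[xy^4+xy^{12}+y^{12}+\delta]_{t+u}\equiv s^{12}v+s^{14}+\delta\,(t^7+u^7)^2 ,
\end{align*}
with $\delta$ equal to $0$ or $1$. So $p_{15}\not\equiv0$. For $8\le L\le14$, (\ref{eight}) gives $p_L\equiv s^4v(t^{L-7}+u^{L-7})\not\equiv0$. Finally, $q_{15}=16$, and (\ref{A}) shows that (\ref{pattern}) holds at $L=16$ with $c_{16}=x$. This starts the induction. Along the way $w_L$ was also found to be non-zero, so
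\begin{equation}
P_L\ne0\quad\text{for all }L\ge1,\qquad\qquad W_L\ne0\quad\text{for all }L\ge4 .
\label{main}
\end{equation}

Thus light-by-light scattering in the Maxwell-Einstein theory has a non-zero leading ultraviolet pole (\ref{ct}) at every loop order. Photon-graviton scattering has one at every order from four loops on. These poles belong to on-shell amplitudes, so they do not depend on the gauge and no field redefinition removes them. The operators $\nabla^{2L-2}F^4$ have different dimensions for different $L$, and each is a new counterterm. Equivalently, the $L$-loop four-photon amplitude contains a non-zero term $G^{L+1}\ln^L\mu$, whose coefficient is fixed by (\ref{rec}) with no free parameter.

This settles what becomes of the counterterm found in \cite{WZ} beyond one loop. The Lee-Wick coupling $a_1$ absorbs none of these divergences. No other finite set of higher derivative terms with free coefficients can absorb them either: the counterterms are polynomials in those coefficients, and (\ref{main}) shows that their constant terms do not vanish. The infinite series expected in \cite{WZ,RS} is therefore present in the gauge sector, with no order missing.

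The result concerns the derivative expansion around flat spacetime. It does not apply to theories in which higher derivative terms are kept in the propagators. Pure gravity has no one-loop divergence to start the recursion, and the corresponding question there remains open.

\end{document}
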